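\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cone}{cone}
\newcommand{\EEnd}{\mathcal{E}nd}
\newcommand{\HHom}{\mathcal{H}om}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
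\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Twisted Fourier--Mukai Partners of Complex Tori and the Kapustin--Orlov Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the twisted Fourier--Mukai partners of a complex torus with an arbitrary holomorphic gerbe. The compact complex manifolds that occur are exactly the principal torus bundles over tori. As applications, we prove the Kapustin--Orlov criterion for all complex tori and all $B$-fields, and we find derived equivalent compact complex threefolds with different first Betti numbers.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=V/\Lambda$ be a compact complex torus of dimension $g$, with complex structure $I$ on $V=\Lambda\otimes\RR$, and let $\alpha\in H^2(X,\OO_X^*)$ be the class of a gerbe. We assume neither that $X$ is algebraic nor that $\alpha$ has finite order. We write gerbes additively, and we denote by $H(\alpha)\in H^3(X,\ZZ)$ the topological class of $\alpha$, regarded as an alternating $3$-form on $\Lambda$.

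For a complex manifold $Y$ with a gerbe $\beta$, let $\D(Y,\beta)$ be the bounded derived category of $\beta$-twisted $\OO_Y$-modules with coherent cohomology. Compact manifolds are always connected.

\begin{definition}
A \textbf{kernel} from $(Y,\beta)$ to $(Y',\beta')$, with $Y$ and $Y'$ compact, is an object of $\D(Y\times Y',p_{Y'}^*\beta'-p_Y^*\beta)$. It is \textbf{invertible} if it has a two-sided inverse for convolution. The two pairs are \textbf{Fourier--Mukai partners} if there is an invertible kernel between them.
\end{definition}

\begin{remark}
For projective manifolds and torsion gerbes, every $\CC$-linear exact equivalence is given by a kernel \cite{CS07}. For complex tori this has to be part of the definition, since generic two-dimensional tori all have equivalent categories of coherent sheaves \cite{Ver08}.
\end{remark}

When $X$ is an abelian variety and $\alpha$ is torsion, the projective partners with torsion gerbes are known. They are moduli spaces of semi-homogeneous sheaves, and so they are again abelian varieties. See \cite{dJO22,Lan24} for $\alpha=0$ and \cite{Li25,Lan26} for the twisted case. We treat all tori, all gerbes and all compact complex partners. The bundles that appear are the following ones.

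\begin{definition}\label{ssh}
Let $Z$ be a complex torus or a torsor under one. Let $P_\xi$ be the line bundle given by $\xi\in Z^\vee=\Pic^0(Z)$. A twisted vector bundle $\E$ on $Z$ is \textbf{simple semi-homogeneous} if there is a finite subgroup $\Sigma(\E)\subset Z^\vee$ such that
\[\EEnd(\E)\cong\bigoplus_{\sigma\in\Sigma(\E)}P_\sigma .\]
\end{definition}

For untwisted bundles on complex abelian varieties this agrees with Mukai's notion \cite{Muk78}. We state the main results in three groups.

\subsection{Partners of Twisted Complex Tori}

Let $X_0\subset X$ be a subtorus with lattice $\Lambda_0$, and let $\E$ be a simple semi-homogeneous $\alpha|_{X_0}$-twisted bundle on $X_0$. We call $(X_0,\E)$ \textbf{admissible} if
\[H(\alpha)(\Lambda_0,\Lambda_0,\Lambda)=0 .\]
In Section 4 we show that this is the condition for $\E$ to deform along all translates of $X_0$ without monodromy in its slope. The resulting sheaves have a moduli space $M(X_0,\E)$. It is a principal bundle over $X/X_0$ with group $X_0^\vee/\Sigma(\E)$, and it carries a gerbe $\beta(X_0,\E)$, the obstruction to a universal sheaf.

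\begin{theorem}[Section 5]\label{main}
The Fourier--Mukai partners of $(X,\alpha)$ are exactly the pairs $(M(X_0,\E),\beta(X_0,\E))$ with $(X_0,\E)$ admissible. The manifold $M(X_0,\E)$ is K\"ahler if and only if it is a torus, and this happens if and only if $H(\alpha)(\Lambda_0,\Lambda,\Lambda)=0$. If $H(\alpha)=0$, then every partner is a torus with a topologically trivial gerbe.
\end{theorem}

\begin{theorem}[Section 5]\label{bundles}
For a compact complex manifold $Y$ the following are equivalent.
\begin{enumerate}
\item For some gerbe $\beta$, the pair $(Y,\beta)$ is a partner of a twisted complex torus.
\item The pair $(Y,0)$ is a partner of a twisted complex torus.
\item $Y$ is a holomorphic principal torus bundle over a complex torus.
\end{enumerate}
\end{theorem}

\begin{remark}
The implication (3)$\Rightarrow$(2) is a case of the duality between torsors and gerbes of Donagi--Pantev \cite{DP08} and Ben-Bassat \cite{BB09}. The admissibility condition is familiar from topological T-duality \cite{BEM04,BRS06}. The main point of the two theorems is that this duality, carried out with semi-homogeneous bundles, produces every partner.
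\end{remark}

\subsection{The Kapustin--Orlov Criterion}

A \textbf{$B$-field} is a real alternating form $B$ on $V$. It defines a gerbe $\alpha_B$, and these are all the gerbes with $H(\alpha)=0$ (see Section 3.2). Following Kapustin and Orlov \cite{KO03}, put
\[\Gamma_X=\Lambda\oplus\Lambda^*,\qquad q(v,\xi)=\xi(v),\qquad
\I_B=\begin{pmatrix} I&0\\ BI+I^tB&-I^t\end{pmatrix}.\]
Here $B$ is viewed as a map $V\to V^*$, and $\I_B$ is a complex structure on $\Gamma_X\otimes\RR$.

\begin{theorem}[Section 6]\label{KO}
Let $X$ and $Y$ be complex tori with $B$-fields $B$ and $B'$. Then $(X,\alpha_B)$ and $(Y,\alpha_{B'})$ are Fourier--Mukai partners if and only if there is an isomorphism $\Gamma_Y\to\Gamma_X$ which preserves $q$ and carries $\I_{B'}$ to $\I_B$.
\end{theorem}

\begin{remark}
For untwisted abelian varieties this is the criterion of Polishchuk and Orlov \cite{Pol96,Orl02}. For abelian varieties with torsion gerbes, sufficiency appears in \cite{KO03}. Necessity was conjectured in \cite[Remark 2.8]{KO03} and proved by Li, Lu and Tang \cite[Theorem 1.1]{LLT25}; see also \cite{Lan26}. The theorem of \cite{KO03} on isomorphisms of $N=2$ superconformal vertex algebras has no algebraicity or torsion hypothesis. As far as we know, the categorical statement has been open in that generality. By Theorem \ref{KO}, any two flat tori with isomorphic $N=2$ vertex algebras have equivalent twisted derived categories.
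\end{remark}

\subsection{Betti and Hodge Numbers of Untwisted Partners}

Popa and Schnell proved that derived equivalent projective manifolds have the same first Betti number, and that in dimension three they have the same Hodge numbers \cite{PS11}. Dualizing one twisted torus along two different subtori shows that both statements fail for compact complex manifolds.

\begin{theorem}[Section 5]\label{betti}
There are compact complex threefolds with $b_1=5$ and $b_1=4$ which are Fourier--Mukai partners, both gerbes being trivial. The Iwasawa manifold, which has $h^{1,0}=3$, has such an untwisted partner with $h^{1,0}=2$.
\end{theorem}

The algebraic classification rests on a $2g$-dimensional group of autoequivalences. When $H(\alpha)\ne0$, translations need not preserve $\alpha$, so we use only the action of $X^\vee$. Its orbits on a partner bound the local homological dimension of the images of points. This bound forces those images to be vector bundles on translates of a subtorus.

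\section{Kernels and Group Actions}

\subsection{Families of Complexes}

Grauert's coherence, semicontinuity and base change theorems and the projection formula are local on the target, where the gerbe is trivial. So they apply to twisted complexes, and kernels compose as usual; see \cite{BB09}. If $E,F\in\D(Y,\beta)$, then $R\HHom(E,F)$ is an untwisted perfect complex. Hence Serre duality holds when $Y$ is compact.

We use Mukai's theorem in its analytic form \cite{Muk81,BBP07}. Let $Z$ be a complex torus of dimension $k$, and let $\PP$ be the normalized Poincar\'e bundle on $Z^\vee\times Z$. Then the derived direct image of $\PP$ to either factor is a skyscraper sheaf of length one at the origin, placed in degree $k$. Consequently $\PP$ is an invertible kernel, with inverse $\PP^{-1}[k]$.

For a complex $K$ on $S\times Y$ we write $K_s$ for its derived restriction to $\{s\}\times Y$. A \emph{skyscraper} always has length one and lies in degree $0$.

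\begin{lemma}\label{flat}
Let $K$ be a twisted perfect complex on $S\times Y$, where $S,Y$ are manifolds and $Y$ is compact.
\begin{enumerate}
\item The set of $s$ for which $K_s$ is a sheaf is open. Over this set $K$ is an $S$-flat sheaf.
\item The set of $s$ for which $K_s$ is a skyscraper is open. Over this set $K$ is a twisted line bundle on the graph of a holomorphic map to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $K_s$ is a sheaf. By Nakayama's lemma and the local criterion for flatness, the stalks of $K$ along $\{s\}\times Y$ are modules flat over $\OO_{S,s}$; compare \cite[Lemma 3.31]{Huy06}. Flatness is an open condition \cite{Fri67} and $Y$ is compact. This gives (1).

Suppose $K_s$ is a skyscraper at $y$. After shrinking $S$, the support of $K$ is finite over $S$ and lies in $S\times D$, where $D$ is a ball around $y$ and the gerbe is trivial on $S\times D$. The direct image of $K$ to $S$ is then a line bundle. The coordinates of $D$ act on it by holomorphic functions, and these define the required map.
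\end{proof}

\begin{corollary}\label{points}
Let $K$ be an invertible kernel from $(Y,\beta)$ to $(Y',\beta')$. Then the support of $K$ surjects onto both factors. If every $K_y$ is a skyscraper, then $(Y,\beta)\cong(Y',\beta')$.
\end{corollary}

\begin{proof}
Both $K$ and its transpose define equivalences, so all fibers of $K$ are nonzero. In the second case $K$ is a twisted line bundle on the graph of a map $f$, so $f^*\beta'=\beta$. The map $f$ is surjective by the first statement, and injective by full faithfulness. It is therefore biholomorphic.
\end{proof}

\subsection{The Action of the Dual Torus}

Let $K$ be an invertible kernel from $(Y,\beta)$ to the twisted torus $(X,\alpha)$. Then
\begin{equation}\label{ext}
\Ext^i(K_y,K_y)\cong\textstyle\bigwedge^iT_yY,\qquad \Ext^*(K_y,K_{y'})=0\quad(y\ne y').
\end{equation}
By Serre duality on $X$, the highest nonzero group $\Ext^i(K_y,K_y)$ has $i=g$. So $\dim Y=g$.

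The first part of the next proposition is an analytic version of a construction of Rouquier \cite{Rou11}, which Olsson extended to algebraic gerbes \cite{Ols25}.

\begin{proposition}\label{action}
There is a holomorphic action of $X^\vee$ on $Y$ such that $K_{\xi\cdot y}\cong K_y\otimes P_\xi$. The identity component $N$ of $\Stab(y)$ does not depend on $y$.
\end{proposition}

\begin{proof}
Conjugate the family of kernels of the functors $-\otimes P_\xi$ by $K$. This gives a twisted complex $R$ on $X^\vee\times Y\times Y$ with $R_0\cong\OO_\Delta$ and $R_\xi\circ R_{\xi'}\cong R_{\xi+\xi'}$. Consider the set of $\xi$ such that $R_{(\xi,y)}$ is a skyscraper for all $y$. It is closed under addition. It contains a neighborhood of $0$, by Lemma \ref{flat} and the compactness of $Y$. So it is all of $X^\vee$. Thus $R$ is a twisted line bundle on the graph of a holomorphic map $X^\vee\times Y\to Y$, and this map is the desired action.

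The identity component of $\Stab(y)$ is a complex torus. It therefore acts trivially on each finite-dimensional space $\OO_{Y,y}/\mathfrak m_y^n$. Hence it acts trivially near $y$, and so on all of $Y$.
\end{proof}

\begin{proposition}\label{length}
Let $c=\dim N$. For all $y\in Y$ and $x\in X$, the minimal free resolution of $K_y$ over $\OO_{X,x}$ has length at most $c$.
\end{proposition}

\begin{proof}
Let $C=Rp_{X^\vee*}(R\EEnd(K_y)\otimes\PP)$, and let $a\colon X^\vee\to Y$ be the orbit map of $y$. For every open $U\subset X^\vee$, the kernel $K$ gives an equivalence $\D(U\times Y,\beta)\cong\D(U\times X,\alpha)$, compatibly with restriction. It sends $\OO_U\boxtimes\OO_y$ to $\OO_U\boxtimes K_y$. It sends a line bundle on the graph of $a$ to $K_y\otimes\PP$. Compute the Ext groups between these two objects on both sides and sheafify in $U$. We find that $C$ has, locally on $X^\vee$, the same cohomology sheaves as
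\[La^*R\HHom(\OO_y,\OO_Y)\cong La^*\OO_y[-g].\]

The map $a$ is a submersion onto a submanifold of codimension $c$. So these sheaves lie in degrees $[g-c,g]$. They are supported on $\Stab(y)$, which has dimension $c$. By Mukai's theorem, the derived fiber of $R\EEnd(K_y)$ at $x$ is
\[R\Gamma\bigl(X^\vee,C\otimes\PP^{-1}|_{X^\vee\times\{x\}}\bigr)[g],\]
and this complex therefore lies in degrees $[-c,c]$. It is also $G^\vee\otimes G$, where $G$ is the derived fiber of $K_y$ at $x$. Hence the cohomology of $G$ lies in at most $c+1$ consecutive degrees.
\end{proof}

\section{Semi-homogeneous Vector Bundles}

\subsection{Bundles of Equal Slope}

The facts in this subsection go back to \cite{Muk78}. We prove them directly from Definition \ref{ssh}.

\begin{lemma}\label{slope}
Let $Z$ be a complex torus with a gerbe.
\begin{enumerate}
\item Let $\F$ be a twisted bundle such that $\EEnd(\F)$ is a sum of torsion line bundles. Then there are an isogeny $\rho\colon Z'\to Z$ and a twisted line bundle $\LL$ with $\rho^*\F\cong\LL^{\oplus\rk\F}$.
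\item Let $\E,\E'$ be simple semi-homogeneous, with $c_1(\E^\vee\otimes\E')=0$. Then $\E'\cong\E\otimes P_\xi$ for some $\xi$.
\item For $\E$ simple semi-homogeneous of rank $r$, we have $\Sigma(\E)=\{\xi:\E\otimes P_\xi\cong\E\}$. This group has order $r^2$ and is killed by $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $\rho$ so that the bundle $\EEnd(\rho^*\F)$ is trivial. Its global sections then map isomorphically to each fiber, so they form a matrix algebra. The matrix units give the decomposition.

(2) Apply (1) to the untwisted bundle $\F=\E^\vee\otimes\E'$. Then $c_1(\LL)=0$, so $\rho_*\rho^*\F$ is a sum of line bundles $P_\xi$. By the Krull--Schmidt theorem \cite{Ati56}, so is its direct summand $\F$. A summand $P_\xi$ of $\F$ gives maps $u\colon\E\otimes P_\xi\to\E'$ and $u'\colon\E'\to\E\otimes P_\xi$ such that $u'u$ has nonzero trace. Both bundles are simple, so $u$ is an isomorphism.

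(3) The last argument with $\E'=\E$ gives one inclusion. Conversely, an isomorphism $\E\otimes P_\xi\cong\E$ gives a nonzero map $P_\xi\to\EEnd(\E)$, so $\xi\in\Sigma(\E)$. The remaining claims follow by taking ranks and determinants.
\end{proof}

\begin{remark}\label{constant}
In a holomorphic family $\E_s$ of simple semi-homogeneous bundles on a fixed torus, $\Sigma(\E_s)$ is locally constant. Indeed, it is a subset of fixed size of the finite group $Z^\vee[r]$, and each condition $\sigma\in\Sigma(\E_s)$ is closed.
\end{remark}

\subsection{Bundles Twisted by a $B$-field}

Let $B$ be a $B$-field on $Z=V/\Lambda$. We realize $\alpha_B$ as the gerbe of $C^\infty$ line bundles with a $(0,1)$-connection satisfying $\bar\partial^2=-2\pi iB^{0,2}$. An $\alpha_B$-twisted bundle is then a $C^\infty$ vector bundle with such an operator. Its \textbf{slope} $c_1/\rk$ is a rational alternating form on $\Lambda$. This realization is compatible with homomorphisms of tori, and $Z$ acts on it by translations.

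The class of $\alpha_B$ is, up to sign, the exponential of $B^{0,2}\in H^2(Z,\OO_Z)$. So every topologically trivial gerbe is of this form. Moreover $\alpha_B\cong\alpha_{B'}$ if $(B-B')^{0,2}$ is the $(0,2)$-part of an integral form.

For $\zeta\in V^*$, let $P_\zeta$ be the trivial line bundle with connection $d-2\pi i\zeta$. This identifies $Z^\vee$ with $V^*/\Lambda^*$. For an alternating form $F$ we write $F(w)=F(w,\cdot)\in V^*$.

\begin{proposition}\label{Bfield}
A rational alternating form $F$ is the slope of a simple semi-homogeneous $\alpha_B$-twisted bundle if and only if $F-B$ has type $(1,1)$. Any such bundle $\E$ satisfies
\[t_w^*\E\cong\E\otimes P_{F(w)}\qquad\text{for all }w\in V.\]
\end{proposition}

\begin{proof}
For an integral form $F$, let $\LL_F$ be a unitary line bundle of constant curvature $-2\pi iF$. Parallel transport along straight segments gives $t_w^*\LL_F\cong\LL_F\otimes P_{F(w)}$.

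Let $\LL$ be a twisted line bundle of slope $F$. Averaging the curvature of a compatible unitary connection shows that $F^{0,2}=B^{0,2}$. Then $\LL\otimes\LL_F^{-1}$ lies in $\Pic^0(Z)$, so the formula holds for $\LL$.

Now let $\E$ be simple semi-homogeneous of slope $F$, and write $\rho^*\E\cong\LL^{\oplus r}$. By the case of line bundles, $F^{0,2}=B^{0,2}$. By Lemma \ref{slope}, there is a homomorphism $\eta\colon V\to Z^\vee/\Sigma(\E)$ with
\[t_w^*\E\cong\E\otimes P_{F(w)}\otimes P_{\eta(w)}.\]
Pulling back by $\rho$ shows that $\rho^*P_{\eta(w)}$ is trivial. So $\eta$ has finite image. Since $V$ is divisible, $\eta=0$.

Conversely, suppose $F^{0,2}=B^{0,2}$. Choose a sublattice $\Lambda'\subset\Lambda$ of finite index which is maximal among those on which $F$ is integral. Let $\rho\colon V/\Lambda'\to Z$ be the isogeny, and put $\E=\rho_*\LL_F$. This is a twisted bundle of slope $F$, and
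\[\EEnd(\E)\cong\rho_*(\LL_F^{-1}\otimes\rho^*\E)\cong\bigoplus_{\lambda\in\Lambda/\Lambda'}\rho_*P_{F(\lambda)}.\]
By maximality, $\lambda\mapsto P_{F(\lambda)}$ embeds $\Lambda/\Lambda'$ in $(V/\Lambda')^\vee$. So $\EEnd(\E)$ is the sum of the elements of the preimage of this subgroup in $Z^\vee$, each taken once.
\end{proof}

\section{Moduli of Semi-homogeneous Bundles along a Subtorus}

In this section $X_0\subset X$ is a subtorus of dimension $k$, and $\pi\colon X\to X_1=X/X_0$ is the quotient map. We write $X_U=\pi^{-1}(U)$ and $Z_t=\pi^{-1}(t)$. The group $\Pic^0(Z_t)$ is canonically $X_0^\vee$. For small $U$ we choose an isomorphism of torsors $X_U\cong U\times X_0$.

\subsection{The Moduli Space and Its Universal Kernel}

\begin{definition}
A \textbf{semi-homogeneous family} along $X_0$ consists of an open cover $\{U_i\}$ of $X_1$ and $\alpha$-twisted bundles $\E_i$ on $X_{U_i}$ such that
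\begin{enumerate}
\item $\E_i|_{Z_t}$ is simple semi-homogeneous for all $t\in U_i$;
\item $c_1(\E_i^\vee\otimes\E_j)|_{Z_t}=0$ for all $t\in U_i\cap U_j$.
\end{enumerate}
Its \textbf{members} are the bundles $\E_i|_{Z_t}\otimes P_\xi$ for $\xi\in X_0^\vee$, regarded as twisted sheaves on $X$.
\end{definition}

Fix such a family. By Lemma \ref{slope} and Remark \ref{constant}, all members have the same rank $r$ and the same group $\Sigma$. The torus $T=X_0^\vee/\Sigma$ acts simply transitively on the isomorphism classes of members supported on a given fiber. By Grauert's theorem we may refine the cover so that $\EEnd(\E_i)\cong\bigoplus_{\sigma\in\Sigma}P_\sigma$ on $X_{U_i}$.

Define $\xi_{ij}\colon U_i\cap U_j\to T$ by $\E_j|_{Z_t}\cong\E_i|_{Z_t}\otimes P_{\xi_{ij}(t)}$. The graph of $\xi_{ij}$ is the locus where a Hom group is nonzero, so it is a closed analytic set. It is proper and bijective over the manifold $U_i\cap U_j$. Hence $\xi_{ij}$ is holomorphic. The cocycle $(\xi_{ij})$ makes the set $M$ of members a holomorphic principal $T$-bundle over $X_1$.

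Put $W=M\times_{X_1}X$. Locally on $M$, the bundles $\E_i\otimes\PP$ give universal families on $W$. Since the members are simple, any two local universal families differ by a line bundle from $M$. So they form a gerbe on $M$. We obtain a class $\beta_M\in H^2(M,\OO_M^*)$ and an $(\alpha-\beta_M)$-twisted universal bundle $\U$ on $W$.

\begin{proposition}\label{invertible}
The direct image $K_M$ of $\U$ to $M\times X$ is an invertible kernel from $(M,\beta_M)$ to $(X,\alpha)$.
\end{proposition}

\begin{proof}
Let $K'$ be the kernel in the opposite direction given by $\U^\vee$. Both $M$ and $X$ are smooth over $X_1$. By transversality, the two convolutions of $K_M$ and $K'$ are direct images of the corresponding convolutions relative to $X_1$. We compute these over $U=U_i$.

Pull back the first relative convolution from $M\times_{X_1}M$ to the \'etale chart $U\times X_0^\vee\times X_0^\vee$. It becomes the direct image along $X_0$ of $\bigoplus_{\sigma\in\Sigma}P_{\sigma+\xi_1-\xi_2}$. By Mukai's theorem this is a line bundle on $\{\xi_2-\xi_1\in\Sigma\}$, placed in degree $k$. So $K'\circ K_M$ is a line bundle on the diagonal of $M$, placed in degree $k$.

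The second relative convolution is a direct image along the fibers of $M\to X_1$. It is a direct summand of the complex obtained after replacing $M|_U$ by its finite \'etale cover $U\times X_0^\vee$. By Mukai's theorem, that complex is a vector bundle on the diagonal of $X_U$, placed in degree $k$. Hence $K_M\circ K'\cong\Delta_*\F[-k]$ for a vector bundle $\F$ on $X$. Computing $K_M\circ K'\circ K_M$ in two ways shows that $\U\otimes\F$ has the same rank as $\U$. So $\F$ is a line bundle.

Both convolutions are thus invertible, and so is $K_M$.
\end{proof}

\begin{remark}\label{rigid}
Suppose that $r=1$ and that $\pi$ has a holomorphic section on which $\alpha$ is trivial. Then $\beta_M=0$. Indeed, the local universal line bundles can be rigidified along the section, and rigidified bundles glue.
\end{remark}

\subsection{Existence and Topology}

Let $c(M)\in H^2(X_1,H_1(T,\ZZ))$ be the Chern class of the principal bundle $M$. Since $H_1(T,\QQ)=H^1(X_0,\QQ)$, we view it in $H^2(X_1,\QQ)\otimes H^1(X_0,\QQ)$. A $3$-form $H$ with $H(\Lambda_0,\Lambda_0,\Lambda)=0$ also defines an element $\overline H$ of this space, namely the map $\lambda\mapsto H(\lambda,\cdot,\cdot)$ on $\Lambda_0$.

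\begin{proposition}\label{exist}
A simple semi-homogeneous twisted bundle $\E$ on $X_0$ is a member of a semi-homogeneous family if and only if $(X_0,\E)$ is admissible. In this case $\E$ determines all the members, and $c(M)=\pm\overline{H(\alpha)}$.
\end{proposition}

\begin{proof}
Using the exponential sequence, define complexes on $X_1$ by
\[\mathcal K'=\cone(\tau_{\le1}R\pi_*\ZZ\to R\pi_*\OO_X),\qquad \mathcal K=\tau_{\le1}\mathcal K'.\]
There is a map $\mathcal K'\to R\pi_*\OO_X^*$ with cone $(\tau_{\ge2}R\pi_*\ZZ)[1]$. The cohomology sheaves of $\mathcal K$ are $\OO_{X_1}^*$ and the sheaf $R^1\pi_*\OO_X/R^1\pi_*\ZZ$ of holomorphic maps to $X_0^\vee$. So $\mathcal K$ represents the stack of line bundles on $X$ with $c_1=0$ on the fibers. Thus a gerbe comes from $H^2(X_1,\mathcal K)$ exactly when it has a semi-homogeneous family of rank one. Topologically $\pi$ is a product. Hence a class $H$ maps to zero in $H^3(X_1,\tau_{\ge2}R\pi_*\ZZ)$ exactly when $H(\Lambda_0,\Lambda_0,\Lambda)=0$.

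Suppose a family $(\E_i)$ exists. Then $(\det\E_i)$ is a family of rank one for $r\alpha$. So $r\alpha$ comes from $H^2(X_1,\mathcal K)$, and admissibility follows. The cocycle of this family is $(r\xi_{ij})$, with values in $X_0^\vee$. By the definition of $\mathcal K$ as a cone, its boundary in $H^2(X_1,R^1\pi_*\ZZ)$ is $\pm\overline{H(r\alpha)}$. This boundary is $r\,c(M)$, which proves the formula.

Suppose $(X_0,\E)$ is admissible. Then $\alpha$ lifts to $H^2(X_1,\mathcal K')$. There is an exact sequence
\[H^2(X_1,\mathcal K)\to H^2(X_1,\mathcal K')\to H^0(X_1,R^2\pi_*\OO_X)=H^2(X_0,\OO_{X_0}),\]
and $H^2(X,\OO_X)$ surjects onto the last term. So $\alpha=\alpha_B+\alpha'$, where $B$ is a $B$-field and $\alpha'$ has a family of rank one. Tensoring with that family reduces us to the case $\alpha=\alpha_B$.

For small $U$, identify $X_U$ with $U\times X_0$ by an affine holomorphic section, and let $t_j$ be affine coordinates on $U$. Then
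\[B^{0,2}=(B|_{X_0})^{0,2}+\bar\partial a,\qquad a=\textstyle\sum_j\bar t_j\eta_j,\]
with constant $(0,1)$-forms $\eta_j$. The pullback of $\E$ to $X_U$, with the operator $\bar\partial-2\pi ia$, is $\alpha_B$-twisted. On each fiber it has the form $\E\otimes P_\xi$. All these bundles have the same slope on the fibers, so they form a family. By Lemma \ref{slope}, $\E$ is a member.

Finally, let $(\E_i)$ and $(\E'_j)$ be two families with a common member. The fiberwise class $c_1(\E_i^\vee\otimes\E'_j)$ is locally constant on $X_1$, so it vanishes everywhere. By Lemma \ref{slope} the two families have the same members.
\end{proof}

For admissible $(X_0,\E)$ we write $M(X_0,\E)=M$ and $\beta(X_0,\E)=\beta_M$.

\begin{corollary}\label{topology}
Let $e$ be the rank of the map $\lambda\mapsto H(\alpha)(\lambda,\cdot,\cdot)$ on $\Lambda_0$. Then $b_1(M)=2g-e$. If $e=0$ then $M$ is a torus, and otherwise $M$ is not K\"ahler. If $H(\alpha)=0$, then $H(\beta_M)=0$.
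\end{corollary}

\begin{proof}
The transgression $H^1(T,\QQ)\to H^2(X_1,\QQ)$ is given by $c(M)$, so it has rank $e$. This gives $b_1(M)$. If $M$ is K\"ahler, the Leray spectral sequence degenerates by Blanchard's theorem \cite{Bla56}, so $e=0$.

If $e=0$, then $c(M)=0$, and the class of $M$ comes from $H^1(X_1,\OO)\otimes\Lie T$. So it comes from a homomorphism $\pi_1(X_1)\to\Lie T$. Hence $M$ is the quotient of $\Lie X_1\times T$ by a discrete subgroup, and is a torus.

The line bundle $\det\U$ trivializes $r(\alpha-\beta_M)$ on $W$. The map $W\to M$ is topologically a product, so it is injective on cohomology. If $H(\alpha)=0$, it follows that $rH(\beta_M)=0$. Since $M$ is then a torus, $H(\beta_M)=0$.
\end{proof}

\section{Classification of Partners}

\subsection{Images of Points}

Let $K$ be an invertible kernel from $(Y,\beta)$ to $(X,\alpha)$. Let $N\subset X^\vee$ be the subtorus of Proposition \ref{action}, and put $c=\dim N$. Let $\pi\colon X\to X_1=N^\vee$ be the dual surjection. Its kernel is a subtorus $X_0$ of codimension $c$, and $X_0^\vee=X^\vee/N$.

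The determinant argument in the next lemma follows \cite{dJO22,Li25}, as does the argument for scheme-theoretic support in Proposition \ref{image}.

\begin{lemma}\label{support}
Each $K_y$ is supported on a single fiber of $\pi$.
\end{lemma}

\begin{proof}
Let $\F$ be a cohomology sheaf of $K_y$, and let $S$ be an irreducible component of its support. Choose a resolution $\nu\colon\tilde S\to S$ on which $\nu^*\F$ modulo torsion is locally free, say of rank $n>0$. For $\xi\in N$ we have $\F\otimes P_\xi\cong\F$. Taking determinants on $\tilde S$ shows that $\nu^*P_\xi^{\otimes n}$ is trivial. Since $N$ is divisible, $\nu^*P_\xi$ is trivial for all $\xi\in N$.

By the maximum principle, a holomorphic section of a flat unitary line bundle on a compact manifold is parallel. So these bundles have trivial holonomy on $\tilde S$. Hence $\pi_1(\tilde S)\to\pi_1(X_1)$ is zero. The map $\tilde S\to X_1$ therefore lifts to $\CC^c$, and is constant. Thus $K_y$ is supported on finitely many fibers. Its support is connected, because $\Hom(K_y,K_y)=\CC$.
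\end{proof}

\begin{lemma}\label{restrict}
Let $i\colon Z_t\to X$ be a fiber of $\pi$, and let $\E,\E'$ be twisted bundles on $Z_t$. If $\Ext^*_X(i_*\E,i_*\E')=0$, then $H^*(Z_t,\E^\vee\otimes\E')=0$.
\end{lemma}

\begin{proof}
The normal bundle of $Z_t$ is trivial. So there is a spectral sequence
\[E_2^{a,b}=H^a(Z_t,\E^\vee\otimes\E')\otimes\textstyle\bigwedge^b\CC^c\ \Longrightarrow\ \Ext^{a+b}_X(i_*\E,i_*\E').\]
If $a$ is minimal with $E_2^{a,0}\ne0$, this term survives.
\end{proof}

\begin{proposition}\label{image}
Up to a shift, $K_y$ is the direct image of a simple semi-homogeneous bundle $\E_y$ on a fiber of $\pi$. Moreover $\Sigma(\E_y)=\Stab(y)/N$.
\end{proposition}

\begin{proof}
We use the following consequence of the acyclicity lemma \cite[Lemme 1.8]{PS73}. Consider a finite free complex of length at most $c$ over a regular local ring, whose homology is supported in codimension at least $c$. Then it is exact except at its right end, where its homology is zero or Cohen--Macaulay of codimension $c$.

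By Proposition \ref{length} and Lemma \ref{support}, this applies to every stalk of $K_y$. So each nonzero cohomology sheaf of $K_y$ is Cohen--Macaulay and has the whole fiber $Z_t$ as its support. It follows that there is only one such sheaf. A local function on $X_1$ vanishing at $t$ acts on it as a nilpotent endomorphism. This endomorphism is zero, because $\Hom(K_y,K_y)=\CC$. So the sheaf is a maximal Cohen--Macaulay module on the manifold $Z_t$, that is, a twisted vector bundle $\E_y$.

Put $\Sigma=\Stab(y)/N$. By \eqref{ext} and Lemma \ref{restrict}, we have $H^*(\EEnd(\E_y)\otimes P_\xi)=0$ for all $\xi\in X_0^\vee$ outside $\Sigma$. The Fourier--Mukai transform of $\EEnd(\E_y)$ therefore has finite support. Transforming back gives
\[\EEnd(\E_y)\cong\bigoplus_{\sigma\in\Sigma}P_\sigma\otimes\F_\sigma,\]
where each $\F_\sigma$ is an iterated extension of trivial line bundles.

An isomorphism $\E_y\otimes P_\sigma\cong\E_y$, its inverse and the trace exhibit $P_\sigma$ as a direct summand of $\EEnd(\E_y)$. So $\F_\sigma\cong\OO\oplus\F'_\sigma$. The bundle $\F'_\sigma$ is again an iterated extension of trivial line bundles, since its transform is supported at the origin. But $h^0(\F_\sigma)=\dim\Hom(\E_y\otimes P_\sigma,\E_y)=1$. Hence $\F'_\sigma=0$.
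\end{proof}

\subsection{Identification with the Moduli Space}

\begin{proposition}\label{structure}
There is a holomorphic principal torus bundle $f\colon Y\to X_1$ such that $K$ is, up to a shift, the direct image of a twisted bundle $\U$ on $Y\times_{X_1}X$. The bundles $\E_y$ are exactly the members of a semi-homogeneous family along $X_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{flat}, the shift in Proposition \ref{image} is independent of $y$. We may thus assume that $K$ is a sheaf, flat over $Y$. The image of its support in $Y\times X_1$ is analytic and maps bijectively to $Y$. So it is the graph of a holomorphic map $f$. This map is invariant under $X^\vee$, and it is surjective by Corollary \ref{points}.

Let $z$ be a local coordinate function on $X_1$. Then $z\circ\pi-z\circ f$ acts on $K$ by an endomorphism which vanishes on every fiber over $Y$. Its cokernel is flat outside a nowhere dense analytic subset of $Y$ \cite{Fri67}, so its image vanishes outside that subset. Since $K$ is flat over $Y$, the image is zero. Hence $K$ is a sheaf $\U$ on the submanifold $Y\times_{X_1}X$. It is flat over $Y$ with locally free fibers, so it is locally free.

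By Remark \ref{constant}, the group $\Sigma=\Stab(y)/N$ is independent of $y$. So $T=X_0^\vee/\Sigma$ acts freely on $Y$. Suppose that $f(y)=f(y')$ and that $y,y'$ lie in different orbits. By \eqref{ext} and Lemma \ref{restrict}, we have $H^*(\E_y^\vee\otimes\E_{y'}\otimes P_\xi)=0$ for all $\xi\in X_0^\vee$. This contradicts Mukai's theorem. Hence $Y/T\to X_1$ is a bijective map of manifolds, and $f$ is a principal $T$-bundle. Pulling back $\U$ along local sections of $f$ gives the family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Admissible pairs give partners, by Propositions \ref{exist} and \ref{invertible}. Conversely, let $K$ be an invertible kernel. Let $M$ be the moduli space of the family in Proposition \ref{structure}. By Proposition \ref{exist}, it has the form $M(X_0,\E)$ with $(X_0,\E)$ admissible. After a shift, $K_M^{-1}\circ K$ sends every skyscraper to a skyscraper. So $(Y,\beta)\cong(M,\beta_M)$ by Corollary \ref{points}. The other statements are in Corollary \ref{topology}.
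\end{proof}

\begin{proof}[Proof of Theorem \ref{bundles}]
Clearly (2) implies (1), and (1) implies (3) by Theorem \ref{main}.

Let $Y\to X_1$ be a principal $T$-bundle over a torus, with cocycle $(\xi_{ij})$. Put $X=X_1\times T^\vee$. On $(U_i\cap U_j)\times T^\vee$ consider the line bundles $\LL_{ij}=(\xi_{ij}\times1)^*\PP$, rigidified along the zero section. There are unique isomorphisms $\LL_{ij}\otimes\LL_{jl}\cong\LL_{il}$ of rigidified bundles, and they are associative by uniqueness. They define a gerbe $\alpha_Y$ on $X$, together with twisted line bundles $\LL_i$ on $X_{U_i}$ such that $\LL_j\cong\LL_i\otimes\LL_{ij}$. The gerbe $\alpha_Y$ is trivial on $X_1\times0$. The family $(\LL_i)$ has moduli space $Y$. By Proposition \ref{invertible} and Remark \ref{rigid}, $(Y,0)$ is a partner of $(X,\alpha_Y)$.
\end{proof}

\subsection{Untwisted Partners}

\begin{proposition}\label{triality}
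Let $Y$ be a principal $T$-bundle over a product of tori $A_1\times A_2$, holomorphically trivial over $A_1\times0$ and over $0\times A_2$. View its Chern class as an element
\[H\in H^1(A_1,\ZZ)\otimes H^1(A_2,\ZZ)\otimes H^1(T^\vee,\ZZ).\]
Then $(Y,0)$ has a partner $(Y',0)$, where $Y'$ is a principal $A_1^\vee$-bundle over $A_2\times T^\vee$ with Chern class $\pm H$.
\end{proposition}

\begin{proof}
Consider the gerbe $\alpha_Y$ on $X=A_1\times A_2\times T^\vee$. Its construction commutes with restriction of $Y$. So $\alpha_Y$ is trivial on the product of any two of the three factors. By Proposition \ref{exist}, $H(\alpha_Y)=\pm H$. The subtorus $A_1$, with a twisted line bundle on it, is therefore admissible. Let $Y'$ be its moduli space. Its Chern class is given by Proposition \ref{exist}. Its gerbe is trivial by Remark \ref{rigid}, applied to the section $0\times A_2\times T^\vee$.
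\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}]
Let $A_1$ be an elliptic curve, and put $A_2=A_1^\vee$ and $T=\CC^*/2^{\ZZ}$. Let $Y$ be the $T$-bundle induced by the Poincar\'e bundle on $A_1\times A_2$. Then $H=c_1(\PP)\otimes\lambda$ with $0\ne\lambda\in H^1(T^\vee,\ZZ)$. Contraction with $H$ has rank $1$ on $H_1(T^\vee,\ZZ)$ and rank $2$ on $H_1(A_1,\ZZ)$. By Corollary \ref{topology}, $b_1(Y)=5$ and $b_1(Y')=4$.

Next let $Y$ be the Iwasawa manifold, the quotient of the complex Heisenberg group by its $\ZZ[i]$-points. It is holomorphically parallelizable, so $h^{1,0}(Y)=3$. It satisfies the hypothesis of Proposition \ref{triality} with $A_1=A_2=T=\CC/\ZZ[i]$. The image of its Chern class in $H^2(A_1\times A_2,\Lie T)$ is a nonzero multiple of $dz_1\wedge dz_2$. Let $w$ be a coordinate on $T^\vee$. Since $\Lie T=H^{0,1}(T^\vee)$, we get
\[H=a\,dz_1\wedge dz_2\wedge d\bar w+\bar a\,d\bar z_1\wedge d\bar z_2\wedge dw,\qquad a\ne0 .\]
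So the Chern class of $Y'$, with values in $\Lie A_1^\vee=H^{0,1}(A_1)$, is a nonzero multiple of $d\bar z_2\wedge dw$.

Every holomorphic $1$-form on $Y'$ is invariant under the torus $A_1^\vee$. A form which is nonzero on the fibers would give a holomorphic connection. Its curvature would represent the Chern class by a form of type $(2,0)$, which is impossible. So all holomorphic $1$-forms come from the base, and $h^{1,0}(Y')=2$.
\end{proof}

\section{The Kapustin--Orlov Criterion}

\subsection{Isotropic Subspaces}

For an alternating form $C$ on $V$, let $e^C$ be the isometry $(v,\xi)\mapsto(v,\xi+C(v))$ of $V\oplus V^*$. Then $\I_B=e^B\I_0e^{-B}$. For a subspace $V'\subset V$ and an alternating form $F$ on $V'$, put
\[L(V',F)=\{(v,\xi)\in V'\oplus V^*:\ \xi|_{V'}=F(v)\}.\]
For a subtorus $Z$ we write $L(Z,F)=L(\Lie Z,F)$.

\begin{lemma}\label{isotropic}
The rational, $\I_B$-stable, maximal isotropic subspaces of $V\oplus V^*$ are exactly the spaces $L(Z,F)$, where $Z$ is a complex subtorus and $F$ is the slope of a simple semi-homogeneous $\alpha_B|_Z$-twisted bundle.
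\end{lemma}

\begin{proof}
A maximal isotropic subspace with projection $V'\subset V$ meets $V^*$ in the annihilator of $V'$. So it equals $L(V',F)$ for a unique $F$. It is rational if and only if $V'$ and $F$ are rational. We have $e^{-B}L(V',F)=L(V',F-B|_{V'})$. This space is $\I_0$-stable if and only if $V'$ is complex and $F-B|_{V'}$ has type $(1,1)$. Now apply Proposition \ref{Bfield}.
\end{proof}

\subsection{The Isometry of a Kernel}

\begin{proposition}\label{isometry}
Let $K$ be an invertible kernel from $(Y,\alpha_{B'})$ to $(X,\alpha_B)$, where $Y$ is a torus. Then there is an isometry $h\colon\Gamma_Y\to\Gamma_X$ carrying $\I_{B'}$ to $\I_B$ such that
\[h(\Lambda_Y^*)=\Gamma_X\cap L(X_0,F_0).\]
Here $X_0$ is the subtorus of Proposition \ref{structure}, and $F_0$ is the slope of the bundles $\E_y$.
\end{proposition}

\begin{proof}
After a shift and a translation of $Y$, the map $f$ of Proposition \ref{structure} is a homomorphism, and $K$ is a bundle $\U$ on the subtorus $W=Y\times_{X_1}X$. It is twisted by the $B$-field $\tilde B=(-B')\oplus B$.

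We first check that $\U$ is simple semi-homogeneous on $W$. For $\sigma\in\Sigma$ choose a lift $\xi\in X^\vee$. By Grauert's theorem, $p_{Y*}(\EEnd(\U)\otimes P_\xi^{-1})$ is a line bundle on $Y$ which commutes with base change. Let $Q_\sigma$ be its pullback to $W$, tensored with $P_\xi$. The natural maps $\bigoplus_\sigma Q_\sigma\to\EEnd(\U)$ and $\U\otimes Q_\sigma\to\U$ are isomorphisms on all fibers over $Y$, hence isomorphisms. So the $Q_\sigma$ are torsion. They are distinct, because they are distinct on the fibers. They form the stabilizer of $\U$ in $W^\vee$, which is a subgroup.

Let $F$ be the slope of $\U$, and put $L=L(W,F)$. By Lemma \ref{isotropic}, $L$ is a rational, $\I_{\tilde B}$-stable, maximal isotropic subspace of $(\Gamma_Y\oplus\Gamma_X)\otimes\RR$. Let $L_\ZZ$ be its lattice of integral points. By Proposition \ref{Bfield},
\[t_w^*K\cong K\otimes P_\zeta\qquad\text{for all }(w,\zeta)\in L.\]

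We claim that $L/L_\ZZ\to(\Gamma_Y\otimes\RR)/\Gamma_Y$ is injective. Suppose that $(w,\zeta)\in L$ has its $Y$-component in $\Gamma_Y$, and let $(v,\xi)$ be its $X$-component. Let $G$ be the kernel of the autoequivalence $t_v^*(-)\otimes P_\xi^{-1}$ of $\D(X,\alpha_B)$. The displayed formula says that $G\circ K\cong K$. Since $K$ is invertible, $G\cong\OO_\Delta$. Comparing supports gives $v\in\Lambda$. Then $P_\xi$ is trivial, so $\xi\in\Lambda^*$. This proves the claim.

Both real tori in the claim have dimension $4g$. So the map is an isomorphism, and $L_\ZZ$ projects isomorphically to $\Gamma_Y$. By the same argument it projects isomorphically to $\Gamma_X$. Thus $L_\ZZ$ is the graph of an isomorphism $\Gamma_Y\to\Gamma_X$ which carries $-q$ to $q$ and $\I_{-B'}$ to $\I_B$. Composing with the automorphism $(v,\eta)\mapsto(v,-\eta)$ of $\Gamma_Y$ gives $h$.

Finally, suppose that $(w,\zeta)\in L$ has $Y$-component $(0,\eta)$ and $X$-component $(v,\xi)$. Then $v\in\Lie X_0$. Restricting the equation $\zeta|_W=F(w)$ to $X_0$ gives $\xi|_{X_0}=F_0(v)$. So $h(\Lambda_Y^*)\subset L(X_0,F_0)$. The stated equality follows, because both sides are primitive sublattices of rank $2g$.
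\end{proof}

\begin{proof}[Proof of Theorem \ref{KO}]
Necessity is Proposition \ref{isometry}. Conversely, let $u\colon\Gamma_Y\to\Gamma_X$ be an isometry carrying $\I_{B'}$ to $\I_B$. By Lemma \ref{isotropic}, the lattice $u(\Lambda_Y^*)$ spans $L(X_0,F_0)$ for a subtorus $X_0$ and a simple semi-homogeneous twisted bundle $\E$ on $X_0$ of slope $F_0$.

The pair $(X_0,\E)$ is admissible, since $H(\alpha_B)=0$. By Corollary \ref{topology}, its moduli space $M$ is a torus, and $\beta_M\cong\alpha_{B''}$ for a $B$-field $B''$. Apply Proposition \ref{isometry} to $K_M$. We get an isometry $h\colon\Gamma_M\to\Gamma_X$ with $h(\Lambda_M^*)=u(\Lambda_Y^*)$.

The isometry $h^{-1}u$ maps $\Lambda_Y^*$ onto $\Lambda_M^*$. On the quotients it induces a complex linear isomorphism $\Lambda_Y\to\Lambda_M$, which we use to identify $Y$ with $M$. Then $h^{-1}u=e^C$ for an integral alternating form $C$. Compatibility with the complex structures says that $\I_{B'+C}=\I_{B''}$. This means that $B'+C-B''$ has type $(1,1)$. Hence $\alpha_{B'}\cong\alpha_{B''}$. So $(Y,\alpha_{B'})\cong(M,\beta_M)$, which is a partner of $(X,\alpha_B)$.
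\end{proof}

\begin{example}
Gerbes of infinite order occur already among the partners of untwisted tori. Let $X$ be a non-algebraic two-dimensional torus containing an elliptic curve $X_0$, and take $\alpha=0$. Then $M(X_0,\OO)=X_0^\vee\times X/X_0$ is an abelian surface $M$. Suppose its gerbe were torsion. It would then come from a rational $B$-field, and Theorem \ref{KO} would make $X\times X^\vee$ isogenous to $M\times M^\vee$. This is impossible, since $X$ is not algebraic.
\end{example}

\end{document}
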